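\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\ntr}{\overline{\operatorname{tr}}\,}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Two random permutations]{Two random permutations: optimal diameter
and mixing time, and a polylogarithmic spectral gap}
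\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Choose $g,h\in\Sym(n)$ uniformly and independently, and consider the Cayley
graph of $\langle g,h\rangle$ with respect to $g^{\pm1},h^{\pm1}$. We prove
that, with probability $1-o(1)$, (a) its diameter is $O(n\log n)$, (b) its
mixing time is $O(n\log n)$, even in $\ell^\infty$, and (c) its spectral gap
is $\gg(\log n)^{-10}$.

The first two bounds are optimal up to a constant factor. The previous
bounds, due to Helfgott, Seress and Zuk, were $n^2$, $n^3$ and $n^{-3}$
respectively, up to powers of $\log n$.

The proofs compare the walks defined by several small perturbations of one
pair $(g,h)$. Their main input is Cassidy's theorem on the action of random
permutations on $k$-tuples, where $k$ is a small power of $n$.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Results}
Given $g,h\in\Sym(n)$, let $S$ be the multiset $\{g,h,g^{-1},h^{-1}\}$ and
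let $G=\langle S\rangle$. The \emph{Cayley graph} $\Gamma(G,S)$ joins $x$ to
$xs$ for all $x\in G$ and $s\in S$. Its \emph{diameter} is the least $\ell$
such that the words of length at most $\ell$ in $S$ exhaust $G$. There are
fewer than $2\cdot3^\ell$ such words that are reduced, so the diameter is
$\gg n\log n$ whenever $G$ contains $\Alt(n)$. For random generators, this
count gives the true order of magnitude.

\begin{thm}\label{thm:diam}
Let $g,h\in\Sym(n)$ be uniform and independent. With probability $1-o(1)$ as
$n\to\infty$,
\[\diam(\Gamma(G,S))\ll n\log n,\]
the implied constant being absolute.
\end{thm}

Two finer invariants come from the lazy random walk, which stays put with
probability $1/2$ and otherwise multiplies by a uniform element of $S$. Write
$\mu^{(k)}$ for its distribution after $k$ steps from the identity. As in
\cite{HSZ}, the \emph{strong mixing time} $t_{\mathrm{mix}}$ is the least $k$
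such that
\[\left|\mu^{(k)}(x)-\frac1{|G|}\right|\le\frac1{2|G|}
\qquad\text{for all }x\in G.\]
It bounds from above both the diameter and the mixing time in total variation.
The \emph{spectral gap} is $\lambda_0-\lambda_1$, where
$1=\lambda_0\ge\lambda_1\ge\dotsb$ are the eigenvalues of
$\mathscr A=\frac14(g+g^{-1}+h+h^{-1})$ acting on functions on $G$.

\begin{thm}\label{thm:mix}
Let $g,h\in\Sym(n)$ be uniform and independent. With probability $1-o(1)$,
\[t_{\mathrm{mix}}\ll n\log n\qquad\text{and}\qquad
\lambda_0-\lambda_1\gg\frac1{(\log n)^{10}},\]
the implied constants being absolute.
\end{thm}

The bound on the mixing time is optimal by the same count of words. The bound
on the gap falls short of showing that $\Gamma(G,S)$ is an expander, and we
leave that question open. We do prove that all sets of size at most
$(n!)^{1-\epsilon}$ expand uniformly (Prop.~\ref{prop:small}), and that the gap
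is bounded below in all irreducible representations of dimension at least
$(n!)^{\epsilon}$ (Cor.~\ref{cor:large}).

We never construct a word of small support. Permutations of small support
enter instead as \emph{differences between generating pairs}. If $t$ is chosen
without looking at $h$, then $(g,th)$ is distributed like $(g,h)$. Evaluate one
random word at several pairs $(g,t_1h),\dotsc,(g,t_Mh)$. We know little about
each value. However, the positions of the values relative to one another change
by conjugates of the $t_j$, and these are controlled by expansion on tuples. It
will follow that the $M$ walks cannot all be trapped in small sets.

We carry this out in \S\ref{sec:small}. In \S\ref{sec:mix} we use tensor powers
to pass from large representations to all representations; this gives the
diameter and the mixing time. A second perturbation argument, in
\S\ref{sec:gap}, gives the spectral gap. Two computations with Young diagrams
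are left to Appendix~\ref{sec:app}.

\subsection{Relation to the previous literature}
For two random generators, Babai and Hetyei \cite{BHe} proved a quasipolynomial
bound on the diameter. Babai and Hayes \cite{BHa}, building on \cite{BBS},
proved a polynomial one, which Schlage-Puchta \cite{SP} lowered to
$O(n^3\log n)$. Helfgott, Seress and Zuk \cite{HSZ} brought in expansion on
triples and obtained
\[\diam(\Gamma(G,S))\ll n^2(\log n)^c,\qquad
t_{\mathrm{mix}},\ (\lambda_0-\lambda_1)^{-1}\ll n^3(\log n)^c.\]
Eberhard and Jezernik \cite{EJ} bounded the diameter by $O(n^2\log n)$ for three
random generators. They suggest that this is the limit of arguments that proceed
through a word of small support.

Kassabov \cite{Kas} constructed generating sets of bounded size for which the
Cayley graphs of $\Sym(n)$ are expanders. Whether random sets do the same is a
well-known problem; see \cite{BL}. Expansion of random permutations on
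$k$-tuples was proved for fixed $k$ in \cite{FJRST}. Following the work on
strong convergence in \cite{BC} and \cite{CGTV}, Cassidy \cite{Cas} reached
$k\le n^{1/20-\epsilon}$.

Our perturbations are akin to the switchings used for random regular graphs.
Jezernik \cite{Jez} also compares generating tuples that differ by a permutation
of small support, in his case to obstruct expansion in powers of $\Alt(n)$.

\subsection{Notation and tools}
Throughout, $n$ is large. Permutations act on the right, and $\Omega_k$ is the
set of $k$-tuples of distinct elements of $[n]=\{1,\dotsc,n\}$. A permutation
$\sigma$ acts on functions by $(\sigma f)(z)=f(z^\sigma)$. We give $\Omega_k$ the
uniform probability measure, and groups the counting measure. Representations
are real and orthogonal. We write $d_\rho$ for the dimension of $\rho$, and
$\ntr$ for the trace divided by the dimension.

The \emph{energy} of a vector $v$ in a representation of $\Sym(n)$ is
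\[\En(v)=\En_{g,h}(v)=\tfrac14\left(\|gv-v\|^2+\|hv-v\|^2\right)
=\langle(1-\mathscr A)v,v\rangle.\]
Let $\delta(\rho)$ be the least energy of a unit vector in $\rho$. Let
$\delta_k=\delta_k(g,h)$ be the least energy of a function on $\Omega_k$ of mean
$0$ and norm $1$. Then $\delta_k$ is non-increasing in $k$, and
\begin{equation}\label{eq:poinc}
\En(f)\ge\delta_k\,\E\|f-\E f\|^2
\end{equation}
for every function $f$ from $\Omega_k$ to a Euclidean space.

For $a_i\in[-1,1]$ we have $1-\prod a_i\le\sum(1-a_i)$. Hence, for unit vectors
$v_i$ and $w_i$,
\begin{equation}\label{eq:tensor}
\Bigl\|\bigotimes_iv_i-\bigotimes_iw_i\Bigr\|^2\le\sum_i\|v_i-w_i\|^2,\qquad
\En\Bigl(\bigotimes_iv_i\Bigr)\le\sum_i\En(v_i).
\end{equation}

For a matrix $X$, not necessarily square, $\|X\|$ is the Hilbert--Schmidt norm
and $|X|=(XX^*)^{1/2}$. Note that $|XO|=|X|$ if $O$ is orthogonal. The inequality
of Araki and Yamagami \cite{AY} states that
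\begin{equation}\label{eq:AY}
\bigl\||X|-|Y|\bigr\|^2\le2\|X-Y\|^2.
\end{equation}

\begin{thm}[Cassidy {\cite[\S1.2]{Cas}}]\label{thm:cas}
Fix $\alpha<1/20$, $\epsilon>0$ and an element $w$ of the group algebra of the
free group $F_2$. With probability $1-o(1)$, for all $1\le k\le n^\alpha$, the
operator norm of $w(g,h)$ on the orthogonal complement of the $\Sym(n)$-invariant
vectors in $(\mathbb C^n)^{\otimes k}$ is within $\epsilon$ of the norm of $w$ on
$\ell^2(F_2)$.
\end{thm}

Call $(g,h)$ \emph{good} if
\[\delta_k(g,h)\ge\tfrac1{10}\quad\text{and}\quad
\delta_k(g,h^{-1}gh)\ge\tfrac1{10}\qquad\text{for all }k\le n^{1/25}.\]
If $x,y$ freely generate $F_2$, then $x,y^{-1}xy$ freely generate a subgroup. By
Kesten's formula, the average of two free elements and their inverses has norm
$\sqrt3/2<9/10$. Thus Thm.~\ref{thm:cas} shows that a random pair is good with
probability $1-o(1)$.

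\section{Expansion of small sets}\label{sec:small}

\begin{prop}\label{prop:small}
For every $\epsilon\in(0,1)$ there is a $\kappa\in(0,1)$ such that, with
probability $1-o(1)$, every $f:\Sym(n)\to\R$ with
$|\supp f|\le(n!)^{1-\epsilon}$ satisfies $\En(f)\ge\kappa\|f\|^2$.
\end{prop}

Put $M=\lceil3/\epsilon\rceil$. Take integers $r$ and $r_1,\dotsc,r_M$ with
\begin{equation}\label{eq:lengths}
n^{1/100}\le r\le n^{1/50},\qquad r\le r_j<2r,
\end{equation}
and let $R=\sum r_j$. Our estimates will be uniform in these integers. Let
$\cC\subset\Sym(n)^M$ consist of the tuples $\tau=(\tau_1,\dotsc,\tau_M)$ of
pairwise disjoint cycles of lengths $r_1,\dotsc,r_M$. We embed $\Sym(n)$
diagonally in $\Sym(n)^M$, on which it acts by right multiplication. The set
$\cC$ is closed under inversion and is a single orbit under conjugation by
$\Sym(n)$. Also, $|\cC|\ge n^{R-M}$. A subset $\cN\subset\cC$ will be called
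\begin{itemize}
\item \emph{sparse} if $|\cN|\le n^{R-r/(4M)}$;
\item \emph{confined} if there are $D_1,\dotsc,D_M\subset[n]$, each of size at
most $(1-1/M)n$, such that every $\tau\in\cN$ satisfies
$|\supp(\tau_j)\setminus D_j|<r/(2M)$ for some $j$;
\item \emph{thin} if it is the union of a sparse set and a confined set.
\end{itemize}

\begin{lem}\label{lem:thin}
Let $X\subset\Sym(n)^M$ with $0<|X|\le(n!)^{M-2}$. Then
$\{\tau\in\cC:\gamma\tau\in X\}$ is thin for some $\gamma\in X$.
\end{lem}

\begin{proof}
Suppose not. Fix $\gamma\in X$ and let $m=\lceil2Mn/r\rceil$. We choose
$\tau^{(1)},\dotsc,\tau^{(m)}\in\cC$ in turn, keeping
$\gamma\tau^{(1)}\dotsm\tau^{(i)}$ in $X$. At step $i$, let $D_j$ be the union of
the supports of $\tau_j^{(1)},\dotsc,\tau_j^{(i-1)}$ if this union has at most
$(1-1/M)n$ points, and let $D_j=\emptyset$ otherwise. The set of available
choices is not thin. So more than $n^{R-r/(4M)}$ of them satisfy
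$|\supp(\tau^{(i)}_j)\setminus D_j|\ge r/(2M)$ for every $j$, and we allow only
these. We get at least $n^{m(R-r/(4M))}$ sequences. In each of them, and for each
$j$, the supports of $\tau_j^{(1)},\dotsc,\tau_j^{(m)}$ cover more than
$(1-1/M)n$ points, since $mr/(2M)\ge n$.

Let us count the sequences $c_1,\dotsc,c_m$ of $r_j$-cycles that cover this many
points and have a given product $\pi$. Write each cycle as
$(x_1\dotsc x_{r_j})$ with its least point first, and list the cycles in the order
$c_m,\dotsc,c_1$. For $1\le a<r_j$, mark the entry $x_{a+1}$ of $c_i$ if $x_a$ is
fixed by each of $c_1,\dotsc,c_{i-1}$. In that case
\[x_{a+1}=x_a^{\,\pi(c_{i+1}\dotsm c_m)^{-1}},\]
so a marked entry is determined by $\pi$ and the entries listed before it. At
least $(1-1/M)n-m$ entries are marked. Choosing the marked positions and then the
unmarked entries, we find at most $2^{mr_j}n^{mr_j-(1-1/M)n+m}$ sequences.

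Multiplying over $j$, we conclude that
\[|X|\ge\frac{n^{m(R-r/(4M))}}{2^{mR}\,n^{mR-(M-1)n+Mm}}=n^{(M-3/2-o(1))n},\]
because $mr=(2M+o(1))n$, $mR=O_M(n)$ and $m=o(n)$. This contradicts the bound
on $|X|$.
\end{proof}

\begin{lem}\label{lem:avoid}
Let $(g,h)$ be good, and put $g'=h^{-1}gh$. Let $\tau\in\cC$ and
$B\subset\Sym(n)^M$. Suppose that there are sets $\cN(\gamma)\subset\cC$, for
$\gamma\in\Sym(n)^M$, either all sparse or all confined, such that
\[\gamma u\in B\ \Longrightarrow\ u\tau u^{-1}\in\cN(\gamma)
\qquad(u\in\Sym(n)).\]
Then every function $f$ of norm $1$ on $\Sym(n)^M$ satisfies
\[\|1_Bf\|\le o(1)+O_M\bigl(\En_{g,g'}(f)^{1/2}\bigr).\]
\end{lem}

\begin{proof}
Let $P$ be the operator of the lazy walk on $g^{\pm1},g'^{\pm1}$, and let $u$ be
the position of this walk after $\ell$ steps. We claim that there are
$\ell\ge\log n$ and $\theta=\theta(M)\in(0,1)$ such that
\begin{equation}\label{eq:rare}
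(P^\ell1_B)(\gamma)=\Prob(\gamma u\in B)\le e^{-4\theta\ell}
\qquad\text{for all }\gamma.
\end{equation}
For $k\le n^{1/25}$, the operator $P$ has norm at most $0.95$ on functions of
mean $0$ on $\Omega_k$. Hence, if $\ell=\lceil100k\log n\rceil$, the image of a
given $k$-tuple under $u^{-1}$ takes each value with probability
$(1+O(n^{-4k}))/|\Omega_k|$.

In the sparse case, take $k=R$. Then $\ell=O(Mr\log n)$, and the probability in
\eqref{eq:rare} is at most $2|\cN(\gamma)|/|\cC|\le2n^{M-r/(4M)}$.

In the confined case, take $k=2$, so that $\ell=O(\log n)$. Put
$Y_j=|\supp(u\tau_ju^{-1})\setminus D_j|$ and $p_j=1-|D_j|/n\ge1/M$. Comparison
with a uniform permutation gives $\E(Y_j-p_jr_j)^2\le2r_j$. By Chebyshev's
inequality, the probability in \eqref{eq:rare} is at most
$8M^3/r\le8M^3n^{-1/100}$. Thus \eqref{eq:rare} holds in both cases.

For any function $\phi$ we have $(P^\ell\phi)^2\le P^\ell(\phi^2)$ pointwise, and
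so
\[\|1_BP^\ell\phi\|^2\le\langle P^\ell1_B,\phi^2\rangle
\le e^{-4\theta\ell}\|\phi\|^2.\]
Write $f=f_1+f_2$, where $f_1$ is the projection of $f$ to the eigenspaces of $P$
with eigenvalue at least $e^{-\theta}$. Then $f_1=P^\ell\phi$ with
$\|\phi\|\le e^{\theta\ell}$, whence $\|1_Bf_1\|\le e^{-\theta\ell}=o(1)$.
Finally,
$(1-e^{-\theta})\|f_2\|^2\le\langle(1-P)f,f\rangle=\En_{g,g'}(f)/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Let $\kappa$ be small in terms of $M$. Say that a pair \emph{fails} if the
conclusion is false for it. Suppose that $(g,h)$ is good and that
$t_1,\dotsc,t_M$ are distinct cycles of $g$ whose lengths satisfy
\eqref{eq:lengths}. We first show that the pairs $(g,t_jh)$ cannot all fail.

Assume that they do. Choose $f_j$ of norm $1$ with
$|\supp f_j|\le(n!)^{1-\epsilon}$ and $\En_{g,t_jh}(f_j)<\kappa$. Put
$f(\gamma)=\prod_jf_j(\gamma_j)$ and $t=(t_1,\dotsc,t_M)\in\cC$. Since $t_j$
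commutes with $g$, the element $(t_jh)^{-1}g(t_jh)$ equals $g'=h^{-1}gh$ for
every $j$. Therefore \eqref{eq:tensor} gives
\begin{equation}\label{eq:joint}
\En_{g,g'}(f)\ll M\kappa,\qquad
\sum_\gamma f(\gamma)f(\gamma th)=\prod_j\langle t_jhf_j,f_j\rangle\ge1-2M\kappa.
\end{equation}

Let $X=(\supp f)\cdot\Sym(n)$. Then
$|X|\le(n!)^{1+(1-\epsilon)M}\le(n!)^{M-2}$. Apply Lemma~\ref{lem:thin} to $X$,
remove the coset $\gamma\Sym(n)$ of the element found, and repeat until nothing is
left. For $\gamma\in X$, let $\cN(\gamma)$ be the set of $\tau\in\cC$ such that
$\gamma\tau$ lies in $X$ and was removed no earlier than $\gamma$. This set is
thin at the element chosen in each coset, and
$\cN(\gamma u)=u^{-1}\cN(\gamma)u$ for $u\in\Sym(n)$. We may thus write
$\cN(\gamma)=\cN_1(\gamma)\cup\cN_2(\gamma)$, with $\cN_1(\gamma)$ sparse,
$\cN_2(\gamma)$ confined and $\cN_i(\gamma u)=u^{-1}\cN_i(\gamma)u$. For
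$\gamma\notin X$ put $\cN_i(\gamma)=\emptyset$. Lemma~\ref{lem:avoid} then applies
to each of the sets
\[B_i(\tau)=\{\gamma:\tau\in\cN_i(\gamma)\}\qquad(i=1,2,\ \tau\in\cC).\]

Put $t'=h^{-1}t^{-1}h$, so that $(\gamma th)t'=\gamma h$. Suppose that both
$\gamma$ and $\gamma th$ lie in $X$. According to which was removed first, we have
$t\in\cN(\gamma)$ or $t'\in\cN(\gamma th)$. By Cauchy--Schwarz and
Lemma~\ref{lem:avoid},
\[\sum_\gamma f(\gamma)f(\gamma th)
\le\sum_{i=1,2}\left(\|1_{B_i(t)}f\|+\|1_{B_i(t')}f\|\right)
\le o(1)+O_M(\sqrt\kappa).\]
For $\kappa$ small, this contradicts \eqref{eq:joint}.

Now let $g,h$ be random, and fix $N$. The numbers of cycles of $g$ of lengths
$i\le\sqrt n$ are jointly within $o(1)$, in total variation, of independent
Poisson variables with means $1/i$ \cite{AT}. There are $\gg\log n$ disjoint
intervals $[r,2r)$ with $r$ as in \eqref{eq:lengths}, and
$\sum_{r\le i<2r}1/i\ge\log2$ for each. So, with probability $1-o(1)$, the
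permutation $g$ has $N$ cycles $t_1,\dotsc,t_N$ with lengths in one such interval.
Choose them as a function of $g$.

Given $g$, each $t_jh$ is uniform. If $(g,h)$ is good, fewer than $M$ of the $N$
pairs $(g,t_jh)$ fail. Taking expectations, we see that a random pair fails with
probability at most $M/N+o(1)$. Since $N$ is arbitrary and $\kappa$ does not depend
on it, this probability is $o(1)$.
\end{proof}

We pass to representations by two standard devices: truncation, as in \cite{GMT},
and high multiplicity of eigenvalues, as in \cite{SX} and \cite{BG}.

\begin{cor}\label{cor:large}
Fix $\epsilon\in(0,1)$. With probability $1-o(1)$, every irreducible $\rho$ with
$d_\rho\ge(n!)^\epsilon$ satisfies $\delta(\rho)\gg_\epsilon1$.
\end{cor}

\begin{proof}
Take $\kappa$ from Prop.~\ref{prop:small}, applied with $\epsilon/2$. Let
$N=(n!)^{1-\epsilon/2}$ and $P=(1+\mathscr A)/2$. Suppose that $p$ is a
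probability distribution on $\Sym(n)$ with $\|p\|^2\ge4/N$. Then
$f=\max(p-1/N,0)$ has support of size at most $N$, and
$\|f\|^2\ge\|p\|^2-2/N\ge\|p\|^2/2$. Hence
$\En(p)\ge\En(f)\ge\kappa\|p\|^2/2$, and
\[\|Pp\|^2\le\langle Pp,p\rangle\le(1-\kappa/4)\|p\|^2.\]
It follows that $\|\mu^{(k)}\|^2\le4/N$ for $k=\lceil4\kappa^{-1}\log n!\rceil$.
As $\rho$ occurs $d_\rho$ times in the regular representation,
\[d_\rho\,(1-\delta(\rho)/2)^{2k}\le\tr P^{2k}=n!\,\|\mu^{(k)}\|^2
\le4(n!)^{\epsilon/2}.\]
This gives $\delta(\rho)\gg\epsilon\kappa$.
\end{proof}

\section{Diameter and mixing time}\label{sec:mix}

To mix in time $O(n\log n)$, it is enough to have a gap proportional to
$\log d_\rho/\log n!$ in each representation.

\begin{prop}\label{prop:dim}
With probability $1-o(1)$, every irreducible representation $\rho$ of $\Sym(n)$
satisfies
\[\delta(\rho)\gg\frac{\log d_\rho}{n\log n}.\]
\end{prop}

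We will show that a suitable tensor power of a vector of low energy has much of
its mass in the representations covered by Cor.~\ref{cor:large}. This can be
detected in a subgroup $\Sym(r)$ with $r=\lfloor n^{1/50}\rfloor$, which is within
the reach of expansion on tuples.

\begin{proof}
Assume that $(g,h)$ is good and that Cor.~\ref{cor:large} holds with
$\epsilon=1/1000$. If $0<\log d_\rho<n^{1/30}$, then Lemma~\ref{lem:lowdim}, with
$k=\lfloor n^{1/25}/2\rfloor$, gives $\delta(\rho)\ge1/40$. So let
$\log d_\rho\ge n^{1/30}$. Take a unit vector $v$ in $\rho$ of energy
$\delta=\delta(\rho)$, and put $R=\lceil100\,n\log n/\log d_\rho\rceil$. We must
show that $R\delta\gg1$, and may suppose that $R\delta\le10^{-4}$.

For $z\in\Omega_r$ and $\pi\in\Sym(r)$, let $\iota_z(\pi)\in\Sym(n)$ send each
$z_i$ to $z_{i^\pi}$ and fix all other points. Let $X_z(v)$ be the matrix whose
rows are the vectors $(r!)^{-1/2}\iota_z(\pi)v$, indexed by $\pi\in\Sym(r)$. Put
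$\psi_z=|X_z(v)|$, so that $\|\psi_z\|=1$. Let $\sigma\in\Sym(r)$ act on matrices
by replacing row $\pi$ with row $\pi\sigma$. Since $\langle\sigma X,X\rangle$
depends only on $XX^*$,
\begin{equation}\label{eq:coeff}
\langle\sigma\psi_z,\psi_z\rangle=\langle\sigma X_z(v),X_z(v)\rangle
=\langle\iota_z(\sigma)v,v\rangle.
\end{equation}

For $s\in\Sym(n)$ we have $\iota_{z^s}(\pi)=s^{-1}\iota_z(\pi)s$, and so
$\psi_{z^s}=|X_z(sv)|$. By \eqref{eq:AY},
$\|\psi_{z^s}-\psi_z\|^2\le2\|sv-v\|^2$. Thus the function $z\mapsto\psi_z$ has
energy at most $2\delta$, and, by \eqref{eq:poinc}, variance at most $20\delta$.
Take $z,z^{(1)},\dotsc,z^{(R)}\in\Omega_r$ uniform and independent, and put
\[\xi=\psi_z^{\otimes R},\qquad
\xi'=\psi_{z^{(1)}}\otimes\dotsb\otimes\psi_{z^{(R)}}.\]
By \eqref{eq:tensor}, $\E\|\xi-\xi'\|^2\le40R\delta$.

For each irreducible $\rho'$, let $w_{\rho'}$ be the squared norm of the
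$\rho'$-isotypic component of $v^{\otimes R}$. The element $\iota_z(\sigma)$ is
uniform in its conjugacy class. So \eqref{eq:coeff} and Schur's lemma give
\[\E\langle\sigma\xi,\xi\rangle=\sum_{\rho'}w_{\rho'}\,\ntr\rho'(\sigma),\qquad
\E\langle\sigma\xi',\xi'\rangle=\ntr\rho^{\otimes R}(\sigma).\]
By linearity, we may replace $\sigma$ here by the projection $Q\in\R[\Sym(r)]$ of
Lemma~\ref{lem:test}. Part (b) of that lemma yields
\[\sum_{\rho'}w_{\rho'}\,\ntr\rho'(Q)\ge\frac9{10}-2\sqrt{40R\delta}\ge\frac34.\]
The $\rho'$ with $\ntr\rho'(Q)\ge1/2$ therefore have total weight at least $1/2$.
By part (a) and Cor.~\ref{cor:large}, they satisfy $\delta(\rho')\gg1$. Hence
\[R\delta\ge\En(v^{\otimes R})\ge\sum_{\rho'}w_{\rho'}\delta(\rho')\gg1.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diam} and of the first bound in Theorem
\ref{thm:mix}]
Let $\omega=\frac12+\frac14(\sgn g+\sgn h)$. In $\rho$, the operator
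$(1+\mathscr A)/2$ has norm $1-\delta(\rho)/2$. By Fourier inversion, for all
$x\in\Sym(n)$,
\[\left|n!\,\mu^{(k)}(x)-1-\omega^k\sgn x\right|
\le\sum_{d_\rho>1}d_\rho^2\,e^{-k\delta(\rho)/2}.\]
Take $k=\lceil Cn\log n\rceil$, with $C$ a large absolute constant. By
Prop.~\ref{prop:dim}, the right side is at most $\sum_{d_\rho>1}d_\rho^{-1}$. This
sum is $O(1/n)$ \cite[Thm.~1.1]{LS}.

If $g$ and $h$ are both even, then $\omega=1$, and $\mu^{(k)}(x)=(2+o(1))/n!$ on
$\Alt(n)$. Otherwise $0\le\omega\le1/2$, and $\mu^{(k)}(x)=(1+o(1))/n!$ on
$\Sym(n)$. So $G$ is $\Alt(n)$ or $\Sym(n)$ accordingly, and in both cases
$\diam(\Gamma(G,S))\le t_{\mathrm{mix}}\le k$.
\end{proof}

\section{The spectral gap}\label{sec:gap}

In this section $L=\log n$ and $k_1=\lfloor n/L^7\rfloor$. What remains is to
treat the action on $k_1$-tuples.

\begin{prop}\label{prop:tuples}
With probability $1-o(1)$, we have $\delta_{k_1}\ge L^{-10}$.
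\end{prop}

\begin{proof}[Proof of the second bound in Theorem \ref{thm:mix}, assuming
Prop.~\ref{prop:tuples}]
Let $\rho$ be irreducible. If $1<d_\rho<2^{\lfloor k_1/2\rfloor}$, then
$\delta(\rho)\ge L^{-10}/4$ by Lemma~\ref{lem:lowdim}. For larger $d_\rho$,
Prop.~\ref{prop:dim} gives $\delta(\rho)\gg L^{-8}$. If $G=\Sym(n)$, then also
$\delta(\sgn)\ge1$. If $G=\Alt(n)$, the graph defined by $S$ on $\Sym(n)$ consists
of two copies of $\Gamma(G,S)$, and the trivial and sign representations account
for the two copies of $\lambda_0$.
\end{proof}

The group $\Sym(K)$ acts on $\Omega_K$ on the left by $(\pi z)_i=z_{i^\pi}$, and
this action commutes with that of $\Sym(n)$. Let $C_0$ be a large absolute
constant. A \emph{$K$-labelling} for $(g,h)$ consists of a representation $V$ of
$\Sym(K)$ and a map $\Psi$ from $\Omega_K$ to the positive semidefinite operators
on $V$, such that
\begin{enumerate}
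\item[(i)] all irreducible constituents of $V$ have dimension at least
$e^{K/20}$;
\item[(ii)] $\Psi(\pi z)=\pi\Psi(z)\pi^{-1}$, $\ \rank\Psi(z)\le e^{K/200}$ and
$\|\Psi(z)\|\le1$ for all $\pi$ and $z$;
\item[(iii)] $\En_{g,h}(\Psi)\le C_0L^{-8}$ and
$\Prob_z(\|\Psi(z)\|<1)\le C_0L^{-8}$.
\end{enumerate}
We show first that a small gap produces a labelling. We then show that the
labellings of $O(L)$ perturbations of $(g,h)$ would jointly take more values than
$\Omega_K$ has points.

\begin{lem}\label{lem:label}
If $(g,h)$ is good and $\delta_{k_1}<L^{-10}$, then $(g,h)$ has a $K$-labelling
for some power of two $K$ with $n^{1/25}\le K\le4k_1$.
\end{lem}

\begin{proof}
\emph{Choice of an eigenfunction.} Let $k$ be the least integer in $[1,k_1]$ that
minimizes $\delta_kk^{1/L}$. Then $\delta_k\le eL^{-10}$, so $k>n^{1/25}$.
Moreover,
\begin{equation}\label{eq:drop}
\delta_k<(j/k)^{1/L}\,\delta_j\qquad(1\le j<k).
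\end{equation}
Let $f$ be an eigenfunction of $1-\mathscr A$ on $\Omega_k$ with mean $0$, norm $1$
and eigenvalue $\delta_k$. Extend it by zero to $[n]^k$. Summation over one
coordinate commutes with $\mathscr A$, and $\delta_{k-1}>\delta_k$. Hence the sum of
$f$ over any one coordinate vanishes identically.

Put $s=\lfloor k/(100L)\rfloor$ and $k'=k-s$. For $x\in[n]^{k'}$, let $f_x$ be the
row vector $(cf(x,y))_{y\in[n]^s}$. Here $c>0$ is chosen so that
$\varphi(x)=\|f_x\|$ has norm $1$ as a function on $\Omega_{k'}$. For each
$\sigma\in\Sym(n)$ there is a permutation matrix $O_\sigma$ such that
\begin{equation}\label{eq:rows}
\E_{x\in\Omega_{k'}}\|f_{x^\sigma}O_\sigma-f_x\|^2=\|\sigma f-f\|^2.
\end{equation}
In particular, $\En(\varphi)\le\delta_k$. Let $\theta=\E\varphi$. By
\eqref{eq:poinc}, $\delta_{k'}(1-\theta^2)\le\delta_k$, and so \eqref{eq:drop} gives
\begin{equation}\label{eq:theta}
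\theta^2\ge1-(k'/k)^{1/L}\gg L^{-2}.
\end{equation}

\emph{Passage to $K$-tuples.} Let $K$ be the power of two with $2k\le K<4k$; then
$K/5\le k'\le K/2$. Let $\cI$ be the set of $k'$-tuples of distinct elements of
$[K]$. For $z\in[n]^K$ and $I\in\cI$, write $z_I=(z_{I_1},\dotsc,z_{I_{k'}})$. Let
$F(z)$ be the matrix with rows $|\cI|^{-1/2}f_{z_I}$, indexed by $I\in\cI$. It has
$n^s\le e^{K/200}$ columns, and $F(\pi z)=\pi F(z)$.

We claim that $F(z)$ is rarely small. For $z\in\Omega_K$ we have
$\|F(z)\|\ge U\varphi(z)$, where $U\varphi(z)=\E_I\,\varphi(z_I)$. Averaging
$\varphi$ over the orderings of its argument leaves $U\varphi$ unchanged and does
not increase the norm or the energy. The result is a function on $k'$-sets. Write
it as $\theta+\sum_{j\ge1}\varphi_j$, with $\varphi_j$ in the irreducible
constituent of shape $(n-j,j)$. The functions $U\varphi_j$ are orthogonal, and, in
terms of falling factorials,
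\[\|U\varphi_j\|^2=\frac{(k')_j\,(n-K)_j}{(K)_j\,(n-k')_j}\,\|\varphi_j\|^2
\le2^{-j}\|\varphi_j\|^2.\]
(By Schur's lemma, it is enough to check this standard identity on the function
$Z\mapsto\prod_{i\le j}(1_Z(2i-1)-1_Z(2i))$.) As $(g,h)$ is good,
$\|\varphi_j\|^2\le10\En(\varphi_j)$ for $1\le j\le n^{1/25}$. Therefore
$\E(U\varphi-\theta)^2\le10\delta_k+2^{-n^{1/25}}\ll L^{-10}$. By
\eqref{eq:theta},
\begin{equation}\label{eq:notsmall}
\Prob_{z\in\Omega_K}\left(\|F(z)\|<3\theta/4\right)\ll L^{-8}.
\end{equation}

\emph{Removal of small constituents.} Let $V\subset\R^{\cI}$ be the sum of the
irreducible subrepresentations of dimension at least $e^{K/20}$, and let $\Pi$ be
the orthogonal projection onto $V$. The space $\R^{\cI}$ embeds in the regular
representation of $\Sym(K)$, and $K$ has $e^{o(K)}$ partitions. So
$\dim V^\perp\le e^{K/10+o(K)}$.

Consider the mean of $F(z)F(z)^*$ over all $z\in[n]^K$. Its $(I,J)$ entry vanishes
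unless $I$ and $J$ have the same underlying set, because $f$ sums to zero in each
coordinate. It is thus block diagonal, and each block is positive semidefinite with
trace at most $\binom K{k'}^{-1}\le e^{-K/4}$. The density of $\Omega_K$ in $[n]^K$
is at least $(1-K/n)^K=e^{-o(K)}$. Hence the mean of $F(z)F(z)^*$ over $\Omega_K$ has
operator norm at most $e^{-K/4+o(K)}$, and
\begin{equation}\label{eq:tail}
\E_{z\in\Omega_K}\|(1-\Pi)F(z)\|^2\le e^{-K/10}.
\end{equation}

Now define
\[\Psi(z)=\frac{|\Pi F(z)|}{\max(\|\Pi F(z)\|,\theta/2)}.\]
Conditions (i) and (ii) hold by construction. The map
$X\mapsto X/\max(\|X\|,\theta/2)$ is $(2/\theta)$-Lipschitz. So \eqref{eq:AY},
\eqref{eq:rows} and \eqref{eq:theta} give
$\En(\Psi)\le8\delta_k/\theta^2\ll L^{-8}$. By \eqref{eq:notsmall} and
\eqref{eq:tail}, we have $\|\Pi F(z)\|\ge\theta/2$ outside a set of measure
$O(L^{-8})$. This proves (iii).
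\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tuples}]
Suppose that $\Prob(\delta_{k_1}<L^{-10})\ge\epsilon>0$ for infinitely many $n$. We
consider only these $n$, and let implied constants depend on $\epsilon$.

If $t$ is a uniform transposition, then $(g,h)$ and $(g,th)$ are both good with
probability $1-o(1)$. There are $O(L)$ possible values of $K$ in
Lemma~\ref{lem:label}. Hence one of them has the following property. Let
$\cT(g,h)$ be the set of transpositions $t$ for which $(g,th)$ has a $K$-labelling.
Let $q(g,h)$ be its density among all transpositions if $(g,h)$ is good, and $0$
otherwise. Then
\begin{equation}\label{eq:q}
\E q\gg1/L.
\end{equation}
Fix a $K$-labelling $\Psi_{g,h}$ for every pair that has one, and put
$\Psi_{g,h}=0$ for the other pairs. We abbreviate $\Psi_{g,th}$ to $\Psi_t$.

\emph{A path that meets one transposition once.} Let $\ell=\lceil CL\rceil$, with
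$C$ a large absolute constant. Choose the following uniformly and independently:
$g,h\in\Sym(n)$; a transposition $t'\in\Sym(n)$; a tuple $x\in\Omega_K$; and a
transposition $\tau=(i\;j)\in\Sym(K)$. Independently, choose two formal words $u$
and $u'$, each a product of $\ell$ independent letters. Each letter is the empty
word, the first generator or the second generator, with probability $1/3$ each. Put
$t=(x_i\;x_j)$. Then $g,h,t,t'$ are independent and uniform, and $x^t=\tau x$. For
$h^*\in\Sym(n)$, define
\[z(h^*)=x^{u(g,h^*)^{-1}},\qquad z'(h^*)=x^{h^*u'(g,h^*)},\]
and write $z=z(h)$, $z'=z'(h)$.

Let $h^*$ be $th$ or $t'h$. In either case $(g,h^*)$ is independent of $(x,u,u')$.
Given $g,h^*,u,u'$, the tuple $z(h^*)$ is therefore uniform, and $z'(h^*)$ is its
image under a fixed word of length at most $2\ell+1$ in $g,h^*$. By (iii),
\begin{equation}\label{eq:path}
\E\|\Psi_{g,h^*}(z(h^*))-\Psi_{g,h^*}(z'(h^*))\|^2\ll\ell^2L^{-8}\ll L^{-6}.
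\end{equation}

Now follow the path from $z$ through $x$ to $z'$ defined by $g$ and $h$, ignoring
empty letters. The probability that some tuple on it meets $\supp t'$ is
$O(\ell K/n)$. Apart from the visit to $x$, its tuples have the form $x^w$, where
$w$ is a non-empty word of length at most $\ell+1$, either in $g,h$ or in
$g^{-1},h^{-1}$. Such a word sends a given point to a given different point with
probability at most $1/(n-1)$, by symmetry. It fixes a given point with probability
$O(\ell^2/n)$, as one sees by exposing the trajectory until it first revisits a
point. Since $K\ge\ell^2$, the probability that one of these tuples meets $\supp t$
is also $O(\ell K/n)$. So, outside an event of probability
$O(\ell K/n)=O(L^{-6})$,
\[z(t'h)=z(th)=z,\qquad z'(t'h)=z',\qquad z'(th)=\tau z'.\]
Together with \eqref{eq:path}, this shows that
\[\Delta(t,t')=\E\left(\|\Psi_t(z)-\Psi_t(\tau z')\|^2
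+\|\Psi_{t'}(z)-\Psi_{t'}(z')\|^2\;\middle|\;g,h,t,t'\right)\]
has mean $O(L^{-6})$.

By \eqref{eq:q}, $\E q^2\gg L^{-2}$. We can thus fix a good pair $(g,h)$ such that
$\cT=\cT(g,h)$ is non-empty and the mean of $\Delta$ over $\cT\times\cT$ is
$O(L^{-4})$. Let $M=\lceil200L\rceil$. Sampling independently from $\cT$, we find
$t_1,\dotsc,t_M\in\cT$ such that
\begin{equation}\label{eq:choice}
\sum_{a\ne b}\Delta(t_a,t_b)\ll M^2L^{-4}.
\end{equation}

\emph{An almost invariant operator of small rank.} For $y\in\Omega_K$, let
$\Phi(y)=\bigotimes_{a=1}^M\Psi_{t_a}(y)$, and put
\[\Sigma=\bigl(\E_y\,\Phi(y)^2\bigr)^{1/2}.\]
This operator acts on a representation of $\Sym(K)^M$ whose irreducible
constituents have dimension at least $e^{MK/20}$. By (ii) and (iii),
\begin{equation}\label{eq:rank}
\|\Sigma\|^2\ge\tfrac12,\qquad\rank\Sigma\le n^Ke^{MK/200}\le e^{MK/100}.
\end{equation}
Write $\tau_a$ for $\tau$ placed in the $a$-th factor of $\Sym(K)^M$.

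Condition the experiment above on our pair $(g,h)$ and on $t=t_a$. The resulting law
of $(\tau,z,z')$ does not depend on $t'$. By (ii) and the triangle inequality,
\begin{equation}\label{eq:Phi}
\E\|\Phi(z)-\tau_a\Phi(z')\tau_a\|^2\le M\sum_{b\ne a}\Delta(t_a,t_b).
\end{equation}
Here $\tau=(i\;j)$ is still uniform. Given $\tau$, the tuple $x$ is uniform subject to
$\{x_i,x_j\}=\supp t_a$. We have $\|v+gv+hv\|^2\le9\|v\|^2-4\En(v)$ for all $v$. So
$(1+g+h)/3$ and its adjoint have norm at most $(43/45)^{1/2}$ on functions of mean
$0$ on $\Omega_2$. For $C$ large, it follows that, given $\tau$, each of $(z_i,z_j)$
and $(z_i',z_j')$ is within $1/n$ of uniform in total variation. The same is then true
of each of $z$ and $z'$, since the remaining coordinates are conditionally uniform.
After changing $z$ and $z'$ on an event of probability $O(1/n)$, we may take each to
be exactly uniform given $\tau$.

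If $X,Y$ are symmetric matrices depending on a point $\omega$ of a finite probability
space, then
\[\|(\E X^2)^{1/2}-(\E Y^2)^{1/2}\|^2\le2\,\E\|X-Y\|^2.\]
This is \eqref{eq:AY} for the matrices obtained by placing the blocks
$\Prob(\omega)^{1/2}X(\omega)$ side by side, and likewise for $Y$. Apply it in
\eqref{eq:Phi} for each $\tau$, sum over $a$ and use \eqref{eq:choice}. We get
\begin{equation}\label{eq:inv}
\sum_{a=1}^M\E_\tau\|\Sigma-\tau_a\Sigma\tau_a\|^2\ll M^3L^{-4}+M/n\ll1/L.
\end{equation}

\emph{The contradiction.} Let $\nu$ be the law of $(i\;j)\in\Sym(K)$ for independent
uniform $i,j\in[K]$, with $(i\;i)$ the identity. The $\ell^2$ estimate of Diaconis and
Shahshahani \cite{DS} gives $K!\,\|\nu^{(m/2)}-1/K!\|^2\le1$ for some even
$m=O(K\log K)$. By Cauchy--Schwarz, $\nu^{(m)}\le2/K!$ everywhere.

Let $\Theta_a$ be the $\nu$-average of the conjugations by the $a$-th factor of
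$\Sym(K)^M$, and let $\Theta=\prod_a\Theta_a$. The $\Theta_a$ are commuting
self-adjoint contractions, so $1-\Theta\le\sum_a(1-\Theta_a)$. By \eqref{eq:rank},
\eqref{eq:inv} and Jensen's inequality,
\begin{equation}\label{eq:lower}
\langle\Theta^m\Sigma,\Sigma\rangle\ge(1-O(1/L))^m\|\Sigma\|^2
\ge e^{-O(K)}\|\Sigma\|^2.
\end{equation}

On the other hand, let $\overline\Sigma$ be the average of $\gamma\Sigma\gamma^{-1}$
over all $\gamma\in\Sym(K)^M$. Its eigenspaces are subrepresentations, so its
eigenvalues are at most $e^{-MK/20}\tr\Sigma$. Each inner product
$\langle\gamma\Sigma\gamma^{-1},\Sigma\rangle$ is non-negative. Therefore
\[\langle\Theta^m\Sigma,\Sigma\rangle\le2^M\langle\overline\Sigma,\Sigma\rangle
\le2^Me^{-MK/20}(\tr\Sigma)^2\le2^Me^{-MK/20}\rank(\Sigma)\,\|\Sigma\|^2.\]
By \eqref{eq:rank}, this is at most $e^{-MK/30}\|\Sigma\|^2$. Since $M\to\infty$, we
have contradicted \eqref{eq:lower}.
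\end{proof}

\appendix
\section{Small and large representations of $\Sym(n)$}\label{sec:app}

The irreducible representations of $\Sym(n)$ correspond to Young diagrams with $n$
boxes. The dimension is the number of standard tableaux, which equals $n!$ divided by
the product of the hook lengths. A diagram has at least as many standard tableaux as
any diagram contained in it.

\begin{lem}\label{lem:lowdim}
Let $k\le n/20$, and let $\rho$ be irreducible with $1<d_\rho<2^k$. Then
$\delta(\rho)\ge\delta_{2k}/4$ for every pair $(g,h)$.
\end{lem}

\begin{proof}
One of $\rho$ and $\rho\otimes\sgn$ has a diagram whose first row, of length $a$ say,
is at least as long as its first column. If $a\le n/10$, all hooks have length at most
$n/5$, and $d_\rho\ge(5/e)^n>2^k$. So $a>n/10\ge2k$.

Suppose that at least $k$ boxes lie below the first row. Take a subdiagram made of
that row and $k$ further boxes. We can fill it by putting $1,\dotsc,k$ at the start of
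the first row and any $k$ of the other $a$ numbers below that row. This gives
$d_\rho\ge\binom ak\ge2^k$, which is false. Hence $a>n-k$.

By Young's rule, $\rho$ or $\rho\otimes\sgn$ occurs in $\R^{\Omega_k}$. In both cases,
every constituent of $\rho\otimes\rho$ occurs in $\R^{\Omega_{2k}}$. For a unit vector
$v$ in $\rho$, the invariant component of $v\otimes v$ has squared norm
$1/d_\rho\le1/2$. Thus $2\En(v)\ge\En(v\otimes v)\ge\delta_{2k}/2$.
\end{proof}

\begin{lem}\label{lem:test}
Let $r=\lfloor n^{1/50}\rfloor$. There is a $Q\in\R[\Sym(r)]$, acting as an orthogonal
projection in every representation, such that the following hold for all irreducible
representations $\rho$ of $\Sym(n)$.
\begin{enumerate}
\item[(a)] If $\ntr\rho(Q)\ge1/2$, then $d_\rho\ge(n!)^{1/1000}$.
\item[(b)] If $\log d_\rho\ge n^{1/30}$ and $R\ge100\,n\log n/\log d_\rho$, then
$\ntr\rho^{\otimes R}(Q)\ge9/10$.
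\end{enumerate}
\end{lem}

\begin{proof}
Put $J_m=\frac1{m-1}\sum_{i=2}^m(1\;i)$. Let $Q$ be the spectral projection of $J_r$
for the interval $[-r^{-1/4},r^{-1/4}]$; it is a polynomial in $J_r$. Up to conjugation
and scaling, $J_m$ is a Jucys--Murphy element. Hence a uniformly chosen eigenvalue of
$\rho(J_m)$ is distributed as $c_m/(m-1)$, where $c_m$ is the content (column minus
row) of the box containing $m$ in a uniform standard tableau; see \cite{OV}.

We first show that, for $r\le m\le n$ and all $R\ge1$,
\begin{equation}\label{eq:JM}
\ntr\Bigl(\bigl(\rho^{\otimes R}(J_r)-\rho(J_m)^{\otimes R}\bigr)^2\Bigr)
\le\frac2{r-1}.
\end{equation}
Let $\theta$ be the normalized trace of a $3$-cycle in $\rho$. For $2\le i\le m$,
\[\ntr\rho\bigl((1\;i)J_m\bigr)=\ntr\rho(J_m^2)=\frac{1+(m-2)\theta}{m-1}=:\beta\ge0.\]
So the left side of \eqref{eq:JM} equals $(1+(r-2)\theta^R)/(r-1)-\beta^R$. If
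$\theta\ge0$, then $\theta\le\beta$. If $\theta<0$, then $|\theta|\le1/(r-2)$. In
either case \eqref{eq:JM} follows. By the Hoffman--Wielandt inequality, the eigenvalues
of the two operators in \eqref{eq:JM} can be paired so that all but a proportion
$O(r^{-1/2})$ of the pairs differ by at most $r^{-1/4}/2$.

(a) Take $R=1$. For every $m\in[r,n]$, the pairing shows that $|c_m|\le2nr^{-1/4}$ with
probability at least $1/2-o(1)$. Summing over $m$, we see that at least $n/3$ boxes have
content at most $2nr^{-1/4}$ in absolute value. Every box has a coordinate that is at
most $\sqrt n$, so these boxes lie in the corner square of side $s=3nr^{-1/4}$. The
part of the diagram inside this square has $N\ge n/3$ boxes and hooks of length at most
$2s$. Hence
\[d_\rho\ge\left(\frac N{2es}\right)^N\ge\left(\frac{r^{1/4}}{50}\right)^{n/3}
\ge(n!)^{1/1000}.\]

(b) For $m\ge2$, put $Y_m=\log\bigl((m-1)/\max(|c_m|,1)\bigr)\in[0,\log n]$. If a
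diagonal box has $a$ boxes to its right, then these have contents $1,\dotsc,a$, and
hook lengths at least $a,\dotsc,1$. The same holds, up to sign, for the boxes below it.
So the product of the numbers $\max(|c_m|,1)$ is at most the product of the hook
lengths. It follows that
\[\sum_{m=2}^nY_m\ge\log d_\rho-\log n.\]
The terms with $m<r$ contribute at most $r\log n=o(\log d_\rho)$. Hence there is an
$m\ge r$ with $\E Y_m\ge(\log d_\rho)/(2n)$.

The sum of $R$ independent copies of $Y_m$ has mean $E\ge50\log n$ and variance at most
$E\log n$. By Chebyshev's inequality, it is at least $E/2\ge\log n$ with probability at
least $0.92$. Since $|c_m|/(m-1)\le e^{-Y_m}$, a proportion at least $0.92$ of the
eigenvalues of $\rho(J_m)^{\otimes R}$ lie in $[-1/n,1/n]$. The pairing now gives
$\ntr\rho^{\otimes R}(Q)\ge0.92-o(1)$.
\end{proof}

\end{document}
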